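\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}[Le]{Proposition}
\newtheorem{Thm}{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\setlength{\parindent}{0pt}\setlength{\parskip}{1ex}

\title{Collapsing ends and symmetries of spaces with special holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider complete manifolds with a parallel spinor, quadratic curvature decay and more than quadratic volume growth. We prove that every continuous family of polynomially short geodesic loops on a large annulus comes from a global isometric circle action. If the end is uniformly simply connected, the volume therefore grows at least like $r^{n-z-o(1)}$, where $z$ is the dimension of a central torus of isometries. No model at infinity is assumed. As an application, we study $\mathrm{Spin}(7)$-manifolds whose end is a torus bundle over a homogeneous cone.
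\end{abstract}

\maketitle

\section{Introduction}

This article shows that on a manifold with special holonomy, collapse at infinity forces exact symmetry.

Many complete metrics with holonomy $G_2$ or $\mathrm{Spin}(7)$ are known whose end is a bundle of circles or tori of bounded size over a cone. The first ones were found by Cveti\v{c}, Gibbons, L\"u and Pope \cite{CGLP}. Further examples are due to Foscolo, Haskins and Nordstr\"om \cite{FHN1}, Foscolo \cite{Fos}, Lehmann \cite{Leh}, Chi \cite{Chi} and Cavalleri \cite{Cav}. All of these constructions start from a group action. The classification of homogeneous $G_2$-structures by Reidegeld \cite{Rei} lists the possible principal orbits if that action has cohomogeneity one.

It is natural to ask if the symmetry of these examples is only a convenient assumption. The theory of Cheeger, Fukaya and Gromov \cite{CFG} provides local symmetries of a collapsed region, but they are isometries of a nearby metric only. Exact results are known if a model at infinity is prescribed. Minerbe \cite{Min} finds a circle action on ALF hyperk\"ahler four-manifolds of cyclic type. Foscolo, Haskins and Nordstr\"om \cite{FHN2} have recently done the same for $G_2$-manifolds which converge at a polynomial rate to a principal circle bundle over a cone. They use a Fredholm theory and a moduli theory adapted to that model. In dimension four, the possible models have been classified \cite{SZ}, but for exceptional holonomy no such classification is available. Our main theorem does not need one.

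Throughout, $(M^n,g)$ is a complete, connected spin manifold with a parallel spinor $\psi$ of length one. This includes the holonomy groups $SU(m)$, $Sp(m)$, $G_2$ and $\mathrm{Spin}(7)$. We denote the distance to a point $p$ by $r$, and we put $B_R=\{r<R\}$ and $V(R)=\mathrm{vol}(B_R)$. We assume that there are $C,\mu>0$ with
\begin{equation}\label{hyp}
|\mathrm{Rm}|\le C(1+r)^{-2},\qquad V(R)\ge C^{-1}R^{2+\mu}\quad\text{for }R\ge1.
\end{equation}
Then $M$ is Ricci-flat and has one end. Let $W_R$ be the unbounded component of $\{r>3R/2\}$. A \emph{loop field} on an open set is a continuous vector field $v$ with $\exp_xv(x)=x$, that is, a continuous family of geodesic loops. Finally, let $T$ be the largest torus in the center of $\mathrm{Isom}_0(M)$ whose Killing fields preserve $\psi$.

\begin{Thm}\label{Main}
Let $(M,g,\psi)$ satisfy \eqref{hyp}, and let $\delta>0$.
\begin{enumerate}
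\item There are $R_0$ and $C$ with the following property. Let $R\ge R_0$, and let $v$ be a loop field on $\{R<r<2R\}$ with $|v|\le R^{1-\delta}$. Then there is a Killing field $K\in\mathrm{Lie}(T)$ with $\exp K=\mathrm{id}_M$ and
\[
|K-v|\le CR^{-\delta}|v|\quad\text{on }\partial W_R .
\]
\item Assume that there is a $\Lambda>4$ such that, for all large $R$, every loop in $\{R/2<r<4R\}$ is contractible in $\{R/\Lambda<r<\Lambda R\}$. Then
\[
V(R)\ge R^{\,n-\dim T-\delta}\quad\text{for all large }R.
\]
In particular, if $V(R_i)\le R_i^{\,n-\delta}$ for one sequence $R_i\to\infty$, then $M$ has an isometric circle action which preserves $\psi$ and commutes with all Killing fields.
\end{enumerate}
\end{Thm}

The exponent $n-\dim T$ is attained by the Taub-NUT metric and by the metrics of \cite{CGLP}. ALH gravitational instantons show that the volume assumption cannot be dropped from (1). Dihedral ALF instantons show that the topological assumption cannot be dropped from (2). We do not know if $\delta$ can be replaced by a constant factor in (2).

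Our second theorem concerns $\mathrm{Spin}(7)$-manifolds. Let $1\le k\le4$ and $m=8-k$. Let $\Sigma^{m-1}$ be a closed, simply connected manifold whose cone $C=((0,\infty)\times\Sigma,\,dr^2+r^2g_\Sigma)$ is Ricci-flat. We say that $M^8$ is \emph{asymptotic to a $T^k$-bundle over $C$} if its end can be identified with $(1,\infty)\times P$ such that
\begin{equation}\label{model}
|\nabla^j(g-dr^2-r^2g_\Sigma-|\theta|^2)|=O(r^{-\nu-j})\quad\text{for all }j\ge0 .
\end{equation}
Here $P\to\Sigma$ is a principal $T^k$-bundle with connection $\theta$, the norm of $\theta$ is taken with respect to a flat metric on $T^k$, and $0<\nu\le1$. For $k=1$ these are the ALC manifolds.

\begin{Thm}\label{Spin}
Let $M$ be a complete manifold with holonomy $\mathrm{Spin}(7)$ which is asymptotic to a $T^k$-bundle over $C$.
\begin{enumerate}
\item $T$ contains a $k$-dimensional torus whose Killing fields are bounded.
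\item We have $k\le b_2(\Sigma)$ and $k\le2$.
\item If $\Sigma$ is homogeneous, then $k=1$ and $\Sigma$ is the nearly K\"ahler $\mathbb{CP}^3$ or $SU(3)/U(1)^2$. In the second case, $SU(3)\times U(1)$ acts on $M$ with cohomogeneity one, and the principal orbit is covered by an Aloff-Wallach space.
\end{enumerate}
\end{Thm}

For ALC metrics over the cone on the flag manifold, the cohomogeneity one ansatz of \cite{Chi,Leh} therefore loses no generality. Results of this type for $G_2$-manifolds are contained in \cite{FHN2} and in the work of Karigiannis and Lotay \cite{KL}.

We prove Theorem \ref{Main} in three steps, for which Sections \ref{SpinSec} and \ref{InfSec} provide the tools. In Section \ref{ExtSec} we show that an approximate symmetry of a single large annulus is close to a global Killing field. The argument imitates the proof of the Hartogs extension theorem by the $\bar\partial$-equation, with Witten's spinor method \cite{Wit} as its analytic input. In Section \ref{LoopSec} we turn short loops into approximate symmetries, and in Section \ref{VolSec} we count them. Theorem \ref{Spin} is proven in Section \ref{HomSec}.

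\section{The parallel spinor}\label{SpinSec}

We regard $\nabla X$ as the endomorphism $w\mapsto\nabla_wX$ and $a\otimes u$ as the endomorphism $w\mapsto a(w)u$. All inner products are real. For an endomorphism $A$ of $TM$ and an orthonormal frame $(e_i)$ we put
\[
\sigma(A)=\sum_ie_i\cdot Ae_i\cdot\psi .
\]
Then $|\tr A|\le|\sigma(A)|$. If $D$ is the Dirac operator, we have
\[
\sigma(\nabla X)=D(X\cdot\psi),\qquad D^2(X\cdot\psi)=(\nabla^*\nabla X)\cdot\psi .
\]
Let $\h$ be the bundle of skew $A$ with $\sigma(A)=0$. It is the stabilizer algebra of $\psi$, and also that of the tensor field $\Psi=\psi\otimes\psi$. Hence
\begin{equation}\label{dist}
\dist(\nabla X,\h)\le C(|L_Xg|+|L_X\Psi|).
\end{equation}

We define a parallel quadratic form $Q$ on endomorphisms by
\begin{equation}\label{Q}
2|\Sym A|^2=|\sigma(A)|^2+(\tr A)^2+Q(A),
\end{equation}
and we use the same letter for its polarization. It has the following properties.
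\begin{enumerate}
\item[(a)] $Q(A,B)=0$ for all $B\in\h$, and $Q(a\otimes u)=0$. Both statements are immediate from \eqref{Q}.
\item[(b)] $\int Q(\nabla Z)=0$ if $Z$ has compact support. Indeed, the formulas of Lichnerowicz and Bochner give $\int|\sigma(\nabla Z)|^2=\int|\nabla Z|^2$ and $2\int|\Sym\nabla Z|^2=\int(|\nabla Z|^2+(\operatorname{div}Z)^2)$.
\item[(c)] If $d\chi$ has compact support, then
\[
\int Q(d\chi\otimes\xi,\nabla Z)=\int Q(d\chi\otimes Z,\nabla\xi).
\]
Indeed, $B^{ij}=Q(e^i\otimes\xi,e^j\otimes Z)$ is skew by (a). Its divergence is $Q(e^i\otimes\xi,\nabla Z)-Q(e^i\otimes Z,\nabla\xi)$, and this is $L^2$-orthogonal to the closed form $d\chi$.
\end{enumerate}

Let $\cD$ be the completion of the compactly supported functions, vector fields or spinors in the norm $\|\nabla s\|_{L^2}$. We write $\av_B$ for the mean value over $B$. We apply Buser's Poincar\'e inequality \cite{Bus} to $|s|$ on the balls $B_{2^j\rho}$ and sum over $j$. By \eqref{hyp}, this yields
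\begin{equation}\label{Hardy}
\av_{B_\rho}|s|^2\le C\rho^{-\mu}\|\nabla s\|_{L^2}^2\qquad(s\in\cD,\ \rho\ge1).
\end{equation}
The map $D:\cD\to L^2$ is an isometry by the Lichnerowicz formula. It is onto, because a harmonic $L^2$-spinor is parallel and hence zero.

\begin{Le}\label{Cousin}
Let $\xi$ be a vector field on an open set $U\subset B_\rho$, where $\rho\ge1$, and let $\eta=\sup\dist(\nabla\xi,\h)$. Let $\chi\in C^\infty(M)$ be such that $|d\chi|\le1$ and $d\chi$ has compact support in $U$. Then there is a smooth vector field $Z\in\cD$, harmonic outside the support of $d\chi$, with $\|\nabla Z\|_{L^2}\le\|d\chi\otimes\xi\|_{L^2}$ and
\[
\|\Sym(d\chi\otimes\xi-\nabla Z)\|_{L^2}^2\le C\rho^{2n}\eta\,(\eta+\sup|\xi|).
\]
\end{Le}

\begin{proof}
Let $\sigma(\nabla Z)$ be the orthogonal projection of $d\chi\cdot\xi\cdot\psi$ onto the closed subspace $\{\sigma(\nabla Z'):Z'\in\cD\}$ of $L^2$. This gives the bound on $\nabla Z$, and $Z$ is smooth by elliptic regularity. We put $A=d\chi\otimes\xi-\nabla Z$ and $s=\sigma(A)$. By construction, $Ds$ is pointwise orthogonal to $TM\cdot\psi$.

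On $U$ we have $d\chi\cdot\xi\cdot\psi=D(\chi\xi\cdot\psi)-\chi D(\xi\cdot\psi)$. It follows that
\[
Ds\equiv-d\chi\cdot\sigma(\nabla\xi)\quad\text{modulo }TM\cdot\psi .
\]
Therefore $|Ds|\le C\eta|d\chi|$. Outside the support of $d\chi$ we obtain $(\nabla^*\nabla Z)\cdot\psi=-Ds=0$. We write $s=D\phi$ with $\phi\in\cD$. Then \eqref{Hardy} gives
\[
\|s\|_{L^2}^2=\int\langle Ds,\phi\rangle\le C\rho^n\eta\,\|s\|_{L^2}.
\]
This bounds the first two terms on the right of \eqref{Q}. For the third one, (a), (b) and (c) give
\[
\int Q(A)=-2\int Q(d\chi\otimes\xi,\nabla Z)=-2\int Q(d\chi\otimes Z,\nabla\xi).
\]
By (a) and \eqref{Hardy}, this is at most $C\eta\int_{B_\rho}|Z|\le C\rho^{2n}\eta\sup|\xi|$.
\end{proof}

\section{Some remarks on the geometry at infinity}\label{InfSec}

We fix a small $c_0>0$ and put $\rho_x=c_0(1+r(x))$. Let $\tilde B_x(s)$ be the ball of radius $s\le100\rho_x$ in $T_xM$ with the metric $\exp_x^*g$. We call it a \emph{local cover}. After rescaling by $\rho_x^{-2}$, these metrics are close to the Euclidean one. Since they are Ricci-flat, all their derivatives are uniformly bounded. We collect some standard facts.

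Every $v\in\tilde B_x(10\rho_x)$ with $\exp_xv=x$ determines a \emph{deck transformation} $\tau$. This is an isometric embedding of $\tilde B_x(50\rho_x)$ into the local cover with $\tau(0)=v$ and $\exp_x\circ\,\tau=\exp_x$. Suppose that an isometry of the rescaled cover moves the points of a ball of definite size by at most $\varepsilon$. Then it is $O(\varepsilon)$-close to the identity in every $C^l$-norm.

Let $N(s)$ be the number of preimages of $x$ in $\tilde B_x(s)$. By path lifting, a point of $B(x,s)$ has at least $N(t)$ preimages in $\tilde B_x(s+t)$ and at most $N(s+t)$ preimages in $\tilde B_x(t)$. For $s\le10\rho_x$ and $f\ge0$, it follows that $N(s)$ is comparable to $s^n/\mathrm{vol}\,B(x,s)$ and that
\[
\av_{B(x,s)}f\le C\av_{\tilde B_x(2s)}f,\qquad\av_{\tilde B_x(s)}f\le C\av_{B(x,s)}f .
\]
By Bishop-Gromov, $\mathrm{vol}\,B(x,\rho_x)$ is comparable to $V(1+r(x))$. The estimate of Cheeger, Gromov and Taylor \cite{CGT} therefore gives
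\begin{equation}\label{inj}
\mathrm{inj}(x)\ge C^{-1}(1+r(x))^{-n}.
\end{equation}

We put $\|X\|_x^2=\av_{B(x,\rho_x)}|X|^2$. A Killing field which vanishes on an open set is zero. Korn's inequality on the local cover and a compactness argument thus show that
\begin{equation}\label{Korn}
\av_{B(x,4\rho_x)}(|X|^2+\rho_x^2|\nabla X|^2)\le C\big(\|X\|_x^2+\rho_x^2\av_{B(x,8\rho_x)}|\Sym\nabla X|^2\big).
\end{equation}

\begin{Le}\label{Chain}
There is a $\kappa$ with the following property. Let $x$ and $y$ be joined by a path in $B_\rho$, where $\rho\ge2$. Let $\Omega$ be the union of the balls $B(w,8\rho_w)$ with $w$ on that path. Then every vector field $X$ on $\Omega$ satisfies
\[
\|X\|_y\le\rho^\kappa\big(\|X\|_x+\|\Sym\nabla X\|_{L^2(\Omega)}\big).
\]
\end{Le}

\begin{proof}
By Bishop-Gromov, $B_\rho$ is covered by $O(\log\rho)$ balls $B(w,\rho_w/4)$. We can therefore choose points $x=w_0,\dots,w_l=y$ on the path with $l=O(\log\rho)$ and $d(w_j,w_{j+1})\le\rho_{w_j}$. We apply \eqref{Korn} at each of them.
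\end{proof}

In particular, Killing fields and their derivatives have polynomial growth.

In the next two sections, $R$ runs through an arbitrary sequence which tends to infinity, and all objects may depend on $R$. A quantity is called \emph{moderate} if it is $O(R^q)$ for some $q$. It is called \emph{negligible} if it is $O(R^{-q})$ for every $q$.

\begin{Le}\label{Disp}
Let $f$ be an isometry of $M$ whose displacement $d(y,f(y))$ is negligible on $B(x,\rho_x/4)$, where $r(x)\le2R$. Then its displacement is negligible on $B(p,\rho_p)$.
\end{Le}

\begin{proof}
By \eqref{inj}, $f$ lifts to an isometry of the local cover with the same displacement on $\tilde B_x(\rho_x/4)$. On $B(x,4\rho_x)$ the displacement is thus larger by a bounded factor at most. We repeat this $O(\log R)$ times along a minimal geodesic to $p$.
\end{proof}

\section{Extension of approximate symmetries}\label{ExtSec}

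\begin{Pro}\label{Hartogs}
Let $\xi$ be a vector field on $U=\{5R/4<r<7R/4\}$ such that $\sup|\xi|$ is moderate and $\sup\dist(\nabla\xi,\h)$ is negligible. Then there is a Killing field $K$ on $M$ such that $\|K\|_p$ is moderate and $\sup_{x\in\partial W_R}\|\xi-K\|_x$ is negligible.
\end{Pro}

\begin{proof}
We choose $\chi$ equal to $0$ on $\{r\le4R/3\}$ and equal to $1$ on $\{r\ge5R/3\}$. With $Z$ from Lemma \ref{Cousin} we define
\[
X=\chi\xi-Z\ \text{ on }B_{7R/4},\qquad Y=(\chi-1)\xi-Z\ \text{ on }\{r>5R/4\}.
\]
Then $\xi=X-Y$ on $U$. The $L^2$-norms of $\Sym\nabla X$ and $\Sym\nabla Y$ on their domains are negligible, and $\|\nabla Z\|_{L^2}$ is moderate. We show that $X$ is close to a Killing field and that $Y$ is small.

\emph{The inner field.} Let $K$ be the orthogonal projection of $X$ onto the Killing fields with respect to $\|\cdot\|_p$. Suppose that $\|X-K\|_p\ge R^{-q}$ along a subsequence. The fields $X'=(X-K)/\|X-K\|_p$ then satisfy $\|\Sym\nabla X'\|_{L^2}\to0$. By Lemma \ref{Chain} and \eqref{Korn}, they are bounded in $W^{1,2}$ on each compact set. A subsequence converges in $L^2_{\rm loc}$ to a Killing field of norm one which is orthogonal to all Killing fields. This is impossible, and so $\|X-K\|_p$ is negligible. Lemma \ref{Chain}, applied to minimal geodesics, shows that $\|X-K\|_x$ is negligible uniformly in $x\in\partial W_R$.

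\emph{The outer field.} Suppose that $\|Y\|_x\ge R^{-q}$ along a subsequence, where $x\in\partial W_R$. Let $\rho=R^b$ with a fixed $b>\max(1,n/\mu)$. We follow a path in $W_R$ from a point near $x$ until it reaches a point $y$ with $r(y)=\rho$. Lemma \ref{Chain} gives $\|Y\|_y\ge2t$, where $t=R^{-q'}$ for some $q'$.

On $\{r>5R/3\}$ the field $Y=-Z$ is harmonic, so $|Y|$ is subharmonic. The mean value inequality and \eqref{Korn} give $|Y|\le C\|Y\|_y$ on $B(y,\rho_y)$. Hence $|Y|\ge t$ on a subset of this ball whose volume is at least $C^{-1}V(2\rho)$. The mean value inequality and \eqref{Hardy} also show that $\sup_{r\ge2R}|Y|$ is moderate. On $\{r\ge2R\}$ we put
\[
f=\log(1+|Y|^2/t^2),\qquad\text{so that }0\le f\le C\log R .
\]

A skew endomorphism $A$ satisfies $2|Au|^2\le|A|^2|u|^2$. With $S=\Sym\nabla Y$ we therefore have
\[
\big|d|Y|^2\big|^2\le\big(2|\nabla Y|^2+C|\nabla Y||S|\big)|Y|^2 .
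\]
Since $\operatorname{div}\nabla|Y|^2=2|\nabla Y|^2$, it follows that
\[
\operatorname{div}\nabla f\ge-Ct^{-2}|\nabla Y||S| .
\]
Let $\zeta$ be a cut-off function which vanishes on $B_{2R}$, equals $1$ outside $B_{3R}$ and satisfies $|d\zeta|\le C/R$. As $f$ is a Lipschitz function of $|Z|$ which vanishes at zero, $\zeta f$ and $\zeta^2f$ are bounded elements of $\cD$. We may thus test the last inequality with $\zeta^2f$ and obtain
\[
\int|d(\zeta f)|^2\le\int|d\zeta|^2f^2+Ct^{-2}\log R\ \|\nabla Z\|_{L^2}\|S\|_{L^2}\le R^n
\]
for large $R$. On the other hand, $\av_{B_{2\rho}}(\zeta f)^2\ge C^{-1}$. Now \eqref{Hardy} gives $1\le CR^{n-b\mu}$, which contradicts the choice of $b$.
\end{proof}

\section{Short loops}\label{LoopSec}

A short loop field is an approximate Killing field, but its error is not negligible. We improve it with a finite difference formula. Such interpolating vector fields are known from averaging theory, see Gelfreich and Vieiro \cite{GV}. For fixed $N$, let $c_j=(-1)^{j-1}\binom Nj/j$. Then
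\begin{equation}\label{diff}
F'(0)=\sum_{j=1}^Nc_j\,(F(j)-F(0))+O\Big(\sup_{[0,N]}|F^{(N+1)}|\Big).
\end{equation}

\begin{Le}\label{Interp}
Let $\tau$ be a map on a rescaled local cover which is $O(\varepsilon)$-close to the identity in every $C^l$-norm. We put $\Theta=\tau^*-1$ and
\[
\xi_N(y)=\sum_{j=1}^Nc_j\exp_y^{-1}(\tau^jy).
\]
Then every tensor field $A$ with bounded derivatives satisfies
\[
L_{\xi_N}A=\sum_{k=1}^N\frac{(-1)^{k-1}}k\,\Theta^kA+O(\varepsilon^{N+1})
\]
in every $C^l$-norm on a smaller ball.
\end{Le}

\begin{proof}
Each application of $\Theta$ gains a factor $\varepsilon$ and costs one derivative. In coordinates, we put $\tau_t=\sum_{k=0}^N\binom tk\Theta^k\mathrm{id}$. Then $\tau_j=\tau^j$ for $j=0,\dots,N$, and $\partial_t^k\tau_t=O(\varepsilon^k)$ for $k\ge1$. By the chain rule, the $(N+1)$-st derivatives of $t\mapsto\exp_y^{-1}\tau_t(y)$ and of $t\mapsto\tau_t^*A$ are $O(\varepsilon^{N+1})$. We apply \eqref{diff} to both functions. Up to errors of this order, we obtain
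\[
\xi_N=\partial_t\tau_t|_{t=0},\qquad L_{\xi_N}A=\sum_jc_j\big((1+\Theta)^j-1\big)A .
\]
The last sum is the truncated logarithm, by \eqref{diff} for the polynomial $\sum_{k\le N}\binom tk\Theta^k$.
\end{proof}

The next proposition contains the first part of Theorem \ref{Main}.

\begin{Pro}\label{Loops}
Let $R$ be sufficiently large, and let $v$ be a loop field on $\{R<r<2R\}$ with $|v|\le R^{1-\delta}$. Then there is a $K\in\mathrm{Lie}(T)$ with $\exp K=\mathrm{id}$ such that, for all $x\in\partial W_R$, the orbit $t\mapsto\exp(tK)x$, $0\le t\le1$, lifts to a path from $0$ to $v(x)$ in the local cover. Moreover, $|K-v|\le CR^{-\delta}|v|$ on $\partial W_R$.
\end{Pro}

\begin{proof}
It suffices to treat an arbitrary sequence of pairs $(R,v)$ with $R\to\infty$. Let $\varepsilon=R^{-\delta}$. On the local cover at a point of $U$, the lift of $v$ defines a deck transformation $\tau(y)=\exp_yv(y)$. After rescaling, it satisfies the assumption of Lemma \ref{Interp}. The vector $\exp_y^{-1}(\tau^jy)$ is obtained by lifting the $j$-fold iterate of the loop at $y$ to $T_yM$. Therefore $\xi_N$ is a well-defined vector field on $U$.

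Lemma \ref{Interp}, applied to the coordinates, gives $\xi_{N'}-\xi_N=O(\varepsilon^{N+1})$ for fixed $N'>N$. We put $\xi=\xi_{N(R)}$, where $N(R)$ tends to infinity so slowly that $\xi-\xi_N=O(\varepsilon^N)$ in $C^l$ for all fixed $N$ and $l$.

\emph{Step 1: a Killing field.} A tensor field $A$ on $M$ satisfies $\Theta A=0$. Hence $L_\xi A$ is negligible if $A$ is $g$, $\Psi$ or a fixed Killing field. By \eqref{dist}, Proposition \ref{Hartogs} applies and yields a Killing field $K$. All derivatives of $\xi-K$ are moderate. By interpolation, $\xi-K$ is negligible in every $C^l$-norm on $\tilde B_x(\rho_x/2)$, uniformly in $x\in\partial W_R$.

\emph{Step 2: it can be chosen central.} Let $\mathfrak z$ be the space of Killing fields which preserve $\Psi$ and commute with all Killing fields. By Step 1, the parallel tensor $L_K\Psi$ is negligible. For a fixed Killing field $K'$, the Killing field $[K,K']$ is negligible near $x$. By Lemma \ref{Chain}, it is negligible near $p$, too. Since the Killing fields form a finite-dimensional space, the distance from $K$ to $\mathfrak z$ is negligible. We may thus assume that $K\in\mathfrak z$.

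\emph{Step 3: it can be chosen periodic.} Let $\tau'$ be the time-one map of $K$ on the local cover. For a function $u$ with bounded derivatives, Taylor's formula gives
\[
u\circ\tau'=\sum_{k\le N}\frac1{k!}K^ku+O(\varepsilon^{N+1}).
\]
Up to $O(\varepsilon^N)$, the operator $K$ is the truncated logarithm of $1+\Theta$. The formal identity $\exp\log(1+\Theta)=1+\Theta$ therefore gives $u\circ\tau'=u\circ\tau+O(\varepsilon^N)$ for every $N$. Thus $\tau'-\tau$ is negligible.

Since $\tau$ covers the identity, the isometry $\exp K$ has negligible displacement near $x$. By Lemma \ref{Disp}, the same holds near $p$. The group $\exp\mathfrak z$ is a closed abelian subgroup of $\mathrm{Isom}(M)$, so $\exp K=\exp K''$ for a negligible $K''\in\mathfrak z$. We replace $K$ by $K-K''$. Then $\exp K=\mathrm{id}$, and hence $K\in\mathrm{Lie}(T)$.

Now $\tau'(0)$ and $\tau(0)=v(x)$ are preimages of $x$ whose distance is negligible. They coincide by \eqref{inj}. Finally, $K=O(\varepsilon)$ in $C^1$ on the rescaled cover, and so $\tau'(0)=K(x)+O(\varepsilon|K(x)|)$.
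\end{proof}

\section{The volume growth}\label{VolSec}

In this section we make the topological assumption of Theorem \ref{Main}(2). We first extend single loops to loop fields.

\begin{Le}\label{Mono}
Let $R\to\infty$, $\varepsilon\to0$ and $r(x)=3R/2$. Let $\tau$ be a deck transformation whose displacement on $\tilde B_x(\rho_x)$ is at most $\varepsilon R$. For large $R$, there is a loop field $v$ on $\{R<r<2R\}$ with $v(x)=\tau(0)$ and $|v|\le C\varepsilon R$.
\end{Le}

\begin{proof}
The map $\tau$ can be continued from one local cover to the next along any geodesic segment of length at most $\rho_y$ which starts at a point $y$. Each step increases its displacement by a bounded factor at most. We cover the closed annulus by a bounded number of balls $B(w,\rho_w/4)$. On the component of their union which contains $x$, we define $v$ by continuation in a bounded number of steps. On the other components we put $v=0$. It remains to show that continuation along a closed path in $\{R/2<r<4R\}$ with a bounded number of steps returns $\tau$.

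We use the fibration theorem on the frame bundle, see \cite{Fuk} and \cite[\S\S1--2]{CFG}. We rescale by $R^{-2}$ and pass to a subsequence. The oriented frame bundles over $\{R/(2\Lambda)<r<2\Lambda R\}$ then converge to a smooth manifold. A neighborhood $F$ of the part over $\{R/\Lambda\le r\le\Lambda R\}$ is a fiber bundle over an open subset of that manifold. Its fibers are infranilmanifolds whose diameters tend to zero. Deck transformations which tend to the identity correspond injectively to elements of the fundamental groups of these fibers, and this is compatible with continuation.

The fundamental groups of the fibers form a local system on $F$. The result of the continuation therefore depends only on the homotopy class in $F$ of a lift of the closed path. By our assumption, this class contains a loop of frames over the single point $x$. Continuation along such a loop does not change $\tau$.
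\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(2)]
Let $x$ be the point with $r(x)=3R/2$ on a ray from $p$, so that $x\in\partial W_R$. By Section \ref{InfSec}, there are at least $C^{-1}R^n/V(R)$ deck transformations with $|\tau(0)|\le\rho_x$. Their $1$-jets at $0$ lie in a bounded part of the frame bundle of the rescaled cover. This bundle has dimension $d=n(n+1)/2$.

Let $\varepsilon=R^{-2\delta}$. We divide that part into $O(\varepsilon^{-d})$ cells of diameter $\varepsilon$. We form the maps $\tau_0^{-1}\tau$, where $\tau_0$ is fixed and both factors lie in the fullest cell. In this way we obtain at least $C^{-1}R^{n-2d\delta}/V(R)$ deck transformations with displacement $O(\varepsilon R)$.

By Lemma \ref{Mono} and Proposition \ref{Loops}, each of them yields an element $K$ of the integer lattice of $\mathrm{Lie}(T)$. The deck transformation can be recovered from the orbit of $K$ through $x$, so these elements are distinct. We have $|K|\le R$ on $\partial W_R$. Since $|K|^2$ is subharmonic and $M\setminus W_R$ is compact, it follows that $\|K\|_p\le R$. There are $O(R^{\dim T})$ such lattice points. Hence
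\[
V(R)\ge C^{-1}R^{\,n-\dim T-2d\delta}.
\]
Since $\delta$ is arbitrary, the theorem is proven.
\end{proof}

\section{$\mathrm{Spin}(7)$-manifolds with a homogeneous cone}\label{HomSec}

Let $M$ be as in Theorem \ref{Spin}, with parallel four-form $\Phi$. From now on, $r$ is the radial coordinate of \eqref{model}. We have $V(R)\sim cR^m$, so \eqref{hyp} holds. There is no parallel vector field on $M$. The isometry group is compact, because the curvature decays but does not vanish identically. Its identity component preserves $\Phi$.

\begin{proof}[Proof of Theorem \ref{Spin}(1)]
Each element of a basis of $\pi_1(T^k)$ defines a loop field on the end, which is asymptotic to the corresponding generator of the $T^k$-action on $P$. For each large $R$, Theorem \ref{Main}(1) gives a lattice element $K$ close to it on $\partial W_R$. By the maximum principle, $|K|\le C$ on $M\setminus W_R$. Thus only finitely many $K$ occur, and one of them occurs for arbitrarily large $R$. It is bounded on $M$. We can choose the same sequence of radii for all $k$ basis elements, and then the resulting fields are linearly independent.
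\end{proof}

A sequence of tensor fields with bounded derivatives on rescaled annuli has a subsequence which converges to an $\R^k$-invariant tensor field on $C\times\R^k$. We call such a limit a \emph{blow-down}. In particular, $C\times\R^k$ has a parallel $\mathrm{Spin}(7)$-structure. A homogeneous tensor field has \emph{degree} $\lambda$ if its norm scales like $r^\lambda$.

Separation of variables for $d+d^*$ expands an invariant closed and coclosed form into homogeneous ones. The terms are $L^2$-orthogonal on each sphere $\{r=\mathrm{const}\}$, and their degrees lie in a discrete set. The next lemma is a version of the three-annulus argument of Cheeger and Tian \cite{CT}.

\begin{Le}\label{Count}
Let $\mathcal V$ be a finite-dimensional space of closed and coclosed forms on $M$. Suppose that all its elements are $O(r^{d_2})$ and that no non-zero element is $O(r^{d_1})$. Then $\mathcal V$ has a blow-down of the same dimension, whose elements are sums of homogeneous forms with degrees in $[d_1,d_2]$.
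\end{Le}

\begin{proof}
Let $|\alpha|_j^2$ be the mean of $|\alpha|^2$ over $\{2^j<r<2^{j+1}\}$, and let $d$ not be a degree. We claim that for large $j$, every non-zero closed and coclosed form satisfies
\[
|\alpha|_{j}\ge2^d|\alpha|_{j-1}\quad\Longrightarrow\quad|\alpha|_{j+1}>2^d|\alpha|_j .
\]
Otherwise, a blow-down of counterexamples gives numbers $a_\lambda\ge0$, not all zero, with $\sum a_\lambda(4^{\lambda-d}+4^{d-\lambda})\le2\sum a_\lambda$. This is impossible.

We choose $d_1'<d_1$ and $d_2'>d_2$ such that $[d_1',d_2']$ contains no additional degrees. By the claim and the growth assumption, $|\alpha|_{j+1}\le2^{d_2'}|\alpha|_j$ on $\mathcal V$ for large $j$. The closed subsets of the unit sphere of $\mathcal V$ on which $|\alpha|_{j+1}\le2^{d_1'}|\alpha|_j$ decrease for large $j$. Their intersection is empty, so they are eventually empty. We now blow down an orthonormal basis for $|\cdot|_j$. The limit is orthonormal and satisfies both growth bounds on the whole cone.
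\end{proof}

\begin{proof}[Proof of Theorem \ref{Spin}(2)]
Let $\mathcal V$ be the $k$-dimensional space of the forms $dK^\flat$, where $K$ runs through the Killing fields from part (1). They are closed, coclosed and $O(r^{-1})$, and they take values in $\mathfrak{spin}(7)$. Suppose that $dK^\flat=O(r^{1-m-\eta})$ with $\eta>0$. Then
\[
\int_{r\le R}|\nabla K|^2=\int_{r=R}\langle K,\nabla_{\mathbf n}K\rangle=O(R^{-\eta}),
\]
where $\mathbf n$ is the unit normal. Hence $K$ is parallel and vanishes. By Lemma \ref{Count}, $\mathcal V$ has a $k$-dimensional blow-down with degrees in $[1-m,-1]$.

We list the closed and coclosed two-forms with such a degree $\lambda$. Their components are functions, one-forms and two-forms on $C$. The functions are constant and thus do not occur. The one-forms are differentials of harmonic functions, and only $r^{1-m}dr$ occurs. For a two-form $r^{\lambda+1}dr\wedge a+r^{\lambda+2}b$, the one-form $a$ is a coclosed eigenform on $\Sigma$ with eigenvalue $(\lambda+2)(\lambda+m-2)$. On coclosed one-forms, the eigenvalues are at least $2(m-2)$ by Bochner's formula. Hence $a=0$, $\lambda=-2$, and $b$ is harmonic.

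The forms of degree $1-m$ are decomposable, and $\mathfrak{spin}(7)$ contains no non-zero decomposable form. The blow-down of $\mathcal V$ therefore projects injectively to $H^2(\Sigma)$, and $k\le b_2(\Sigma)$. If $k\ge3$, the holonomy of $C$ lies in $SU(2)$. For $m=5$ the cone then has a parallel vector field, and for $m=4$ its link is an Einstein three-manifold. In both cases $\Sigma$ is a sphere, which contradicts $k\le b_2(\Sigma)$.
\end{proof}

Now let $\Sigma$ be homogeneous. The closed, simply connected homogeneous five-manifolds are $S^5$, $S^2\times S^3$ and $SU(3)/SO(3)$. All of them have $b_2\le1$, and so $k=1$. Then $\Sigma$ is nearly K\"ahler with $b_2>0$. By Butruille's classification \cite{But}, it is $\mathbb{CP}^3$ or $SU(3)/U(1)^2$. We assume from now on that $\Sigma=SU(3)/U(1)^2$, so that $b_2=2$ and $b_3=0$. The cone has holonomy $G_2$, and we need three facts about it.
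\begin{enumerate}
\item[(i)] There is no harmonic function with degree in $(-5,0)$ and no harmonic vector field with degree in $(-5,0]$. Indeed, $\lambda(\lambda+5)$ is an eigenvalue of a connection Laplacian on $\Sigma$, and $C$ has no parallel vector field.
\item[(ii)] A homogeneous harmonic vector field with degree in $(0,1)$ is the gradient of a harmonic function \cite{CT}, \cite[Lemma 2.17]{HS}.
\item[(iii)] The Laplacian on coclosed primitive $(1,1)$-forms on $\Sigma$ has no eigenvalue in $(0,12)$ \cite{MS}, \cite[Proposition 6.3]{KL}.
\end{enumerate}
Let $\mathcal H$ be the span of the vector fields from (ii), and let $\ell=\dim\mathcal H$.

\begin{Le}\label{Four}
The invariant, closed, anti-self-dual, homogeneous four-forms on $C\times\R$ with degrees in $[-4,0)$ span a space of dimension at most $\ell+2$.
\end{Le}

\begin{proof}
Such a form $\alpha$ is determined by its contraction with the $\R$-direction. This is a closed and coclosed three-form $r^{\lambda+2}dr\wedge a+r^{\lambda+3}b$ on $C$, and
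\[
da=(\lambda+3)b,\qquad d^*b=(\lambda+4)a,\qquad d^*a=0,\qquad db=0 .
\]
For $\lambda\in[-4,-3]$, the only solutions are harmonic $a$ with $\lambda=-4$ and harmonic $b$ with $\lambda=-3$. They contribute two dimensions.

Let $-3<\lambda<0$. The form $\alpha$ is obtained by letting a trace-free symmetric tensor $h$ act on $\Phi$. Since $\alpha$ is closed and coclosed, $h$ is divergence-free and lies in the kernel of the Lichnerowicz Laplacian. By (i), its components in the $\R$-direction vanish. The Euler field $E=r\partial_r$ of $C$ satisfies $\nabla E=\mathrm{id}$ and $\mathrm{Rm}(E,\cdot)=0$. Hence $h(E,\cdot)$ is harmonic of degree $\lambda+1$, and it lies in $\mathcal H$ by (i) and (ii).

If $h(E,\cdot)=0$, then $a$ is obtained by letting $h$ act on the fundamental two-form of $\Sigma$. It is therefore a primitive $(1,1)$-form. Its eigenvalue is $(\lambda+3)(\lambda+4)\in(0,12)$, so $a=0$ by (iii), and then $b=0$. These degrees thus contribute at most $\ell$ dimensions.
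\end{proof}

We obtain the Killing fields by comparing this number with the number of harmonic vector fields. A count of this kind is used by Law \cite{Law} on ALE spaces.

\begin{proof}[Proof of Theorem \ref{Spin}(3)]
Let $Z\in\mathfrak{su}(3)\oplus\mathcal H$ be homogeneous of degree $\lambda\in(0,1]$. We lift it horizontally to the end, where its Laplacian is $O(r^{\lambda-2-\nu})$, with the corresponding bounds on all derivatives. Since the fibers have bounded length, a field with such bounds differs from its circle average by $O(r^{-q})$ for every $q$. We solve the Poisson equation for the average on the end of $C\times\R$, with a slightly larger, non-critical weight. This improves the error by a factor $r^{-\nu/2}$. After finitely many steps the error is $O(r^{-6})$. By \eqref{Hardy}, it is then removed by a decaying element of $\cD$. We obtain a harmonic field $X_Z=Z+O(r^{\lambda-\nu'})$ on $M$, with some $\nu'>0$.

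We choose these fields for a homogeneous basis and extend $Z\mapsto X_Z$ linearly. After decreasing $\nu'$, all of them satisfy $\nabla X_Z=O(1)$ and $\Sym\nabla X_Z=O(r^{-\nu'})$. The function $\operatorname{div}X_Z$ is harmonic and decays, so it vanishes. The $\Lambda^2_7$-part of $dX_Z^\flat$ is bounded and lies in the kernel of $\nabla^*\nabla$. Each of its blow-downs is a bounded harmonic section of $\Lambda^2_7\cong TC$ on the whole cone, and is zero by (i). This part therefore decays and vanishes, too. It follows that
\[
\alpha_Z=L_{X_Z}\Phi=d(X_Z\lrcorner\,\Phi)
\]
is exact, anti-self-dual and $O(r^{-\nu'})$.

Suppose that $\alpha_Z=O(r^{-4-\eta})$. Its restriction to $\{R\}\times P$ is $O(R^{-\eta})$ with respect to a fixed metric on $P$. It has a primitive $\beta$ with an $L^2$-bound of the same order. The integral of $\beta\wedge\alpha_Z$ over $P$ does not depend on the choice of the primitive. Therefore
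\[
\int_{r\le R}|\alpha_Z|^2=-\int_{\{R\}\times P}\beta\wedge\alpha_Z=O(R^{-2\eta}),
\]
and $\alpha_Z=0$. By Lemmas \ref{Count} and \ref{Four}, the map $Z\mapsto\alpha_Z$ has rank at most $\ell+2$. Its kernel thus has dimension at least six, and it consists of those $Z$ for which $X_Z$ is a Killing field. The kernel meets $\mathcal H$ trivially, since a gradient which is a Killing field of $C$ is parallel.

The Killing fields of the form $Z+O(r^{1-\nu'})$ with $Z\in\mathfrak{su}(3)$ form a compact Lie algebra, and the leading term is a homomorphism to $\mathfrak{su}(3)$. Its image has dimension at least six. Proper subalgebras of $\mathfrak{su}(3)$ have dimension at most four, so the homomorphism is onto, and it splits. Together with the central circle from part (1), we obtain an almost effective action of $SU(3)\times U(1)$. Far out on the end, its orbits have dimension seven.

A principal orbit carries an invariant $G_2$-structure. By \cite[Theorem 1]{Rei}, it is covered by an Aloff-Wallach space or by $SU(3)/U(1)^2\times S^1$. In the second case, the generator $K$ of the circle is orthogonal to the $SU(3)$-orbits, and $K^\flat/|K|^2$ is closed. Then $dK^\flat$ is a decomposable element of $\mathfrak{spin}(7)$, so $K$ is parallel. This is impossible, and Theorem \ref{Spin} is proven.
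\end{proof}

\end{document}
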